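\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Sharp thresholds for equations driven by fBm]{Sharp regularity thresholds for setvalued and single-valued dynamical systems driven by fractional noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study evolution equations in a Hilbert space driven by a fractional Brownian motion with Hurst parameter $H\in(1/2,1)$, whose diffusion coefficient has H\"older regularity $\eta$. The solutions generate a multivalued random dynamical system if $\eta>1/H-1$. For a Lipschitz drift this system is almost surely single-valued if $\eta\ge1/H$. In infinite dimensions both conditions are optimal, endpoints included, and the counterexamples work for almost every path of the noise. In finite dimensions the second threshold drops to $\eta=1$: Lipschitz coefficients, with no ellipticity assumption, give path-by-path uniqueness for all initial conditions at once and a random dynamical system of homeomorphisms.
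\end{abstract}
\maketitle

\section{Introduction}

The subject of this article is the equation
\begin{equation}\label{P}
du(t)=(Au(t)+F(u(t)))\,dt+G(u(t))\,d\omega(t),\qquad u(0)=u_0\in V,
\end{equation}
where $V$ is a Hilbert space, $-A$ is positive and self-adjoint with compact inverse, $F$ is continuous with linear growth, and $\omega$ is a path of a fractional Brownian motion (fBm) with Hurst parameter $H\in(1/2,1)$.

Garrido-Atienza, Schmalfu\ss{} and Valero \cite{GSV} proved that for Lipschitz $G$ the solutions of \eqref{P} generate a strict multivalued random dynamical system. Their theorem leaves two questions. How far can the regularity $\eta$ of $G$ be lowered? And when $F$ is Lipschitz, is the system really multivalued for typical paths of the noise?

For finite-dimensional equations, deterministic methods give existence for $\eta>1/H-1$ and uniqueness for $\eta>1/H$, see \cite{Ly,NR,D08}. Davie \cite{D08} also treats the borderline case of uniqueness and shows that these exponents are sharp for general driving paths. In his counterexamples the coefficient is tailored to the path, so they do not decide what happens for a fixed coefficient and almost every path. For evolution equations and differentiable $G$ we refer to \cite{MN,GLT,CGGS,ALT} and to the review \cite{Gal}.

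Probabilistic methods go below $1/H$ when the noise is nondegenerate. Improving on \cite{MP}, Matsuda and Mayorcas \cite{MM} proved uniqueness among adapted solutions in finite dimensions, for elliptic $G$ and $\eta>1/(2H)$. They left open path-by-path uniqueness, that is, uniqueness among all solutions for almost every fixed path, as well as the existence of a flow. These are the properties that a random dynamical system requires. They are known for additive noise and irregular drift, see \cite{BLM} for a recent result. To our knowledge, uniqueness for general Lipschitz $G$, the analogue of It\^o's theorem, was open even among adapted solutions.

We prove the following.
\begin{itemize}
\item[(a)] If $\eta>1/H-1$, then \eqref{P} generates a strict multivalued random dynamical system $\Phi$ (Theorem \ref{mrds}). Whenever $\dim V=\infty$, there is a $G$ with $\eta=1/H-1$ for which almost surely no solution exists (Theorem \ref{nonex}).
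\item[(b)] If $\dim V<\infty$ and $F,G$ are Lipschitz, then on an invariant set of full measure $\Phi$ is single-valued and consists of homeomorphisms (Theorem \ref{fin}). This fails for $\eta<1$.
\item[(c)] In any dimension, $\Phi$ is almost surely single-valued if $F$ is Lipschitz and $\eta\ge1/H$ (Theorem \ref{crit}). If $\dim V=\infty$ and the spectrum of $A$ satisfies the mild gap condition \eqref{gap}, there is a $G$, of every regularity $\eta<1/H$, for which $\Phi$ is almost surely multivalued (Theorem \ref{nonun}).
\end{itemize}
Thus for Lipschitz coefficients the setvalued framework is unavoidable for the heat semigroup, and is never needed in finite dimensions. We do not determine the almost sure existence threshold in finite dimensions, and (b) does not cover the non-Lipschitz elliptic coefficients of \cite{MM}.

The positive part of (a) is a compactness argument in the spirit of \cite{GSV}. The main tool for (b) is a splitting of the fBm into a forward and a backward part, a fractional counterpart of the Lyons--Zheng decomposition \cite{LZ}. After averaging over the initial condition, it gives Gaussian bounds for $\int h(u)\,d\omega$ in terms of $\sup|h|$ alone. These play the role of Davie's estimate \cite{D07} for additive Brownian noise. Reading the linearized equation as a linear Young equation follows \cite{Le,MM}. Time reversal, and the passage from an almost Lipschitz flow to path-by-path uniqueness, were used in the additive Brownian case by Shaposhnikov \cite{Sh}. The endpoint in (c) adapts the count of dyadic scales in \cite[Section 3]{D08}. The counterexamples exploit the fast modes of $A$, which are correlated with the recent increments of the noise and thereby create a drift.

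Section \ref{s2} collects the assumptions and the estimates for the integrals. Section \ref{s3} deals with existence and Section \ref{s4} with the multivalued system. Uniqueness is proved in Sections \ref{s5} and \ref{s6}. Section \ref{s7} contains the counterexamples and ends with a parabolic equation.

\section{Preliminaries}\label{s2}

Let $(V,\|\cdot\|,(\cdot,\cdot))$ be a real separable Hilbert space, of finite or infinite dimension. The operator $-A$ is self-adjoint with compact inverse, eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$ and orthonormal eigenbasis $(e_i)$. Put $S(t)=e^{tA}$ and $V_\delta=D((-A)^\delta)$. For $\delta>0$ the embedding $V_\delta\subset V$ is compact. By the spectral theorem, for $0\le s<t$ and $h>0$,
\begin{equation}\label{sg}
\begin{gathered}
\|S(t)-S(s)\|\le\frac{t-s}{t},\qquad \|(-A)^\delta S(t)\|\le c\,t^{-\delta}e^{-\lambda_1t/2},\\
\|(S(h)-\mathrm{id})AS(t)\|\le\frac ct\min\Big(1,\frac ht\Big).
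\end{gathered}
\end{equation}

The drift $F:V\to V$ is continuous with $\|F(u)\|\le L(1+\|u\|)$. For $\eta\in(0,1]$, a map $G:V\to L(V)$ belongs to $\cG^\eta$ if
\[
\|G(u)-G(v)\|\le L(\|u-v\|^\eta+\|u-v\|).
\]
For $\eta\in(1,2]$ it belongs to $\cG^\eta$ if it has a bounded, $(\eta-1)$-H\"older Fr\'echet derivative. These classes decrease with $\eta$, and $\cG^1$ contains the coefficients of \cite{GSV}. We fix $\beta$ with
\begin{equation}\label{beta}
1/2<\beta<H,\qquad \beta(1+\eta)>1,
\end{equation}
which is possible exactly when $\eta>1/H-1$. The constants $c,C$ may change from line to line.

For $J=[a,b]$, let $[g]_{\alpha,J}$ be the $\alpha$-H\"older seminorm of $g$ and $\osc_Jg$ the diameter of $g(J)$. The space $C^\alpha_\alpha(J)$ consists of the continuous functions with
\[
\|g\|_{\alpha,\alpha,J}:=\sup_J\|g\|+\sup_{a\le s<t\le b}\Big(\frac{t-a}{t-s}\Big)^\alpha\|g(t)-g(s)\|<\infty .
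\]
This is the weighted space of \cite{CGGS,GSV} with an equivalent norm. We omit $J$ when it is clear. Note that $\|S(\cdot)u_0\|_{\beta,\beta}\le2\|u_0\|$, and that $\|w\|_{\beta,\beta,J}\le2|J|^\beta[w]_{\beta,J}$ if $w(a)=0$.

If $g\in C^\alpha$, $\omega\in C^\beta$ and $\alpha+\beta>1$, the Young integral $\int g\,d\omega$ is the limit of its Riemann sums and obeys the usual chain rule \cite{FV}. It agrees with the integral defined by fractional derivatives \cite{Za}. Let $\mathcal D_k$ be the partition of $[s,t]$ into $2^k$ equal intervals. Comparing successive dyadic Riemann sums gives
\begin{equation}\label{dy}
\Big\|\int_s^tg\,d\omega-g(s)(\omega(t)-\omega(s))\Big\|\le\sum_{k\ge0}\sum_{I\in\mathcal D_k}\osc_Ig\,\osc_I\omega\le c[g]_\alpha[\omega]_\beta(t-s)^{\alpha+\beta}.
\end{equation}

\begin{lemma}\label{young}
Let $1-\beta<\alpha<1$, $g\in C^\alpha_\alpha(J,L(V))$ and $\omega\in C^\beta(J,V)$. For $a<s<t\le b$,
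\[
\Big\|\int_s^tg\,d\omega\Big\|\le c\|g\|_{\alpha,\alpha,J}[\omega]_{\beta,[s,t]}(t-s)^\beta .
\]
In particular the integral extends by continuity to $s=a$.
\end{lemma}
\begin{proof}
If $s'<t'$ lie in the $i$-th interval of $\mathcal D_k$, then $(t'-s')/(t'-a)\le1/i$. Now use the first inequality in \eqref{dy} and $\sum_k2^{-k\beta}\sum_{i\le2^k}i^{-\alpha}<\infty$.
\end{proof}

Let $Y\in C^\beta([0,T],V)$ with $Y(0)=0$, extended by zero to negative times. Define $\cC Y(t)=\int_0^tS(t-r)\,dY(r)$ coordinatewise in the basis $(e_i)$. The next lemma is a form of the classical maximal H\"older regularity.

\begin{lemma}\label{conv}
For $0\le s<t\le T$ and $h\ge t-s$,
\begin{equation}\label{mr}
\|\cC Y(t)-\cC Y(s)\|\le\|Y(t)-Y(s)\|+c\sum_{\tau\in\{s,t\}}\int_0^\infty\min\Big(1,\frac hr\Big)\|Y(\tau)-Y(\tau-r)\|\frac{dr}r .
\end{equation}
Moreover $[\cC Y]_\beta+\sup_t\|\cC Y(t)\|_{V_{1/2}}\le c[Y]_\beta$, with $c$ independent of $T$.
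\end{lemma}
\begin{proof}
We may take $h=t-s$. Integration by parts in each coordinate gives
\begin{align*}
\cC Y(s)&=-\int_0^\infty AS(r)(Y(s)-Y(s-r))\,dr,\\
\cC Y(t)-\cC Y(s)&=S(h)(Y(t)-Y(s))-\int_0^hAS(r)(Y(t)-Y(t-r))\,dr+(S(h)-\mathrm{id})\cC Y(s).
\end{align*}
All the claims follow from \eqref{sg} and $1/2<\beta<1$.
\end{proof}

\section{Existence of solutions}\label{s3}

In this section $\omega$ is any locally $\beta$-H\"older path, $G\in\cG^\eta$, and \eqref{beta} holds. Since $\beta>1/2$, we may assume $\eta\le1$. We write $\theta_s\omega=\omega(s+\cdot)-\omega(s)$. For $u\in C^\beta_\beta([0,T],V)$ we have
\begin{equation}\label{comp}
\|G(u)\|_{\eta\beta,\eta\beta}\le c(1+\|u\|_{\beta,\beta}),
\end{equation}
so by Lemma \ref{young} the path
\[
Y_u(t)=\int_0^tF(u(r))\,dr+\int_0^tG(u(r))\,d\omega(r)
\]
is well defined and $\beta$-H\"older.

\begin{definition}
A (mild) solution of \eqref{P} on $[0,T]$ is a function $u\in C^\beta_\beta([0,T],V)$ such that $u=\mathcal Tu:=S(\cdot)u_0+\cC Y_u$. The set of functions on $[0,\infty)$ that are solutions on every $[0,T]$ is denoted by $\mathcal F(u_0,\omega)$.
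\end{definition}

This is the variation of constants formula of \cite{GSV}. It does not depend on the choice of $\beta$: if $\omega$ is $\beta'$-H\"older with $\beta<\beta'<1$, then Lemmas \ref{young} and \ref{conv} put every solution in $C^{\beta'}_{\beta'}$.

\begin{lemma}\label{cat}
If $u$ is a solution on $[0,T]$ for $\omega$ and $0<s<T$, then $u(s+\cdot)$ is a solution for $\theta_s\omega$. If $v$ is a solution for $\theta_T\omega$ with $v(0)=u(T)$, then the concatenation of $u$ and $v$ is a solution for $\omega$.
\end{lemma}
\begin{proof}
Let $Y\in C^\beta$ with $Y(0)=0$. A continuous function $u$ equals $S(\cdot)u(0)+\cC Y$ if and only if
\begin{equation}\label{coord}
d(u,e_i)=-\lambda_i(u,e_i)\,dt+d(Y,e_i)\quad\text{for all }i,
\end{equation}
and then $u\in C^\beta_\beta$ by Lemma \ref{conv}. The equations \eqref{coord} are preserved when $u$ and the increments of $Y$ are translated or concatenated. By additivity of the integrals, the new pair again satisfies $Y=Y_u$.
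\end{proof}

\begin{lemma}\label{cont}
Let $u^n\to u$ uniformly on $[0,T]$ with $\sup_n\|u^n\|_{\beta,\beta}<\infty$, and let $\omega^n\to\omega$ in $C^\beta$. Then $Y_{u^n}$, formed with $\omega^n$, converges to $Y_u$ in $C^\beta$.
\end{lemma}
\begin{proof}
The ranges of the $u^n$ lie in one compact set, so $F(u^n)\to F(u)$ and $G(u^n)\to G(u)$ uniformly. By \eqref{comp} and interpolation, $G(u^n)\to G(u)$ in $C^\alpha_\alpha$ for $1-\beta<\alpha<\eta\beta$. Apply Lemma \ref{young}.
\end{proof}

\begin{theorem}\label{ex}
The set $\mathcal F(u_0,\omega)$ is nonempty, and every solution extends to an element of it. For every solution on $[0,T]$, the seminorm $[Y_u]_\beta$ is bounded in terms of $A,\beta,\eta$ and upper bounds for $T$, $L$, $\|G(0)\|$, $\|u_0\|$ and $[\omega]_{\beta,[0,T]}$.

If $u_0^n\to u_0$, $\omega^n\to\omega$ locally in $C^\beta$ and $u^n\in\mathcal F(u_0^n,\omega^n)$, then a subsequence of $(u^n)$ converges in every $C^\beta_\beta([0,T],V)$ to an element of $\mathcal F(u_0,\omega)$.
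\end{theorem}
\begin{proof}
On $[0,\tau]$ with $\tau\le1$, Lemmas \ref{young} and \ref{conv} and \eqref{comp} give
\begin{equation}\label{apr}
[Y_u]_\beta\le c(1+[\omega]_\beta)(1+\|u\|_{\beta,\beta}),\qquad\|\mathcal Tu\|_{\beta,\beta}\le2\|u_0\|+c\tau^\beta[Y_u]_\beta .
\end{equation}
For small $\tau$, depending on $[\omega]_\beta$ but not on $u_0$, we obtain $\|\mathcal Tu\|_{\beta,\beta}\le2\|u_0\|+\frac12(1+\|u\|_{\beta,\beta})$. Hence $\mathcal T$ preserves the set $\{\|u\|_{\beta,\beta}\le4\|u_0\|+1\}$, and all its fixed points lie there. This set is closed and convex in $C([0,\tau],V)$. On it $\mathcal T$ is continuous for the uniform norm by Lemma \ref{cont}, and has relatively compact image by Lemma \ref{conv} and the Arzel\`a--Ascoli theorem. Schauder's theorem gives a solution on $[0,\tau]$. Iterating with Lemma \ref{cat} gives global solutions and, by \eqref{apr}, the bound on $[Y_u]_\beta$.

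For the last claim, this bound, Lemma \ref{conv} and a diagonal argument give a subsequence that is bounded in every $C^\beta_\beta([0,T],V)$ and converges locally uniformly. Lemmas \ref{cont} and \ref{conv} allow us to pass to the limit in the equation, in the norm of $C^\beta_\beta$.
\end{proof}

\section{The multivalued random dynamical system for \eqref{P}}\label{s4}

Let $\Omega$ be the space of paths $\omega:\R\to V$ with $\omega(0)=0$ whose restriction to each $[-n,n]$ lies in the $C^\beta$-closure of the smooth functions. It is a Polish space. Let $\PP$ be the law of a two-sided fBm with Hurst parameter $H$ and trace class covariance $Q\ne0$. It is proved in \cite[Section 4]{GSV} that $(\Omega,\mathcal B(\Omega),\PP,\theta)$ is an ergodic metric dynamical system. We fix $v_*\in V$ with $(Qv_*,v_*)=1$, so that $\xi=(\omega,v_*)$ is a standard scalar fBm.

A strict multivalued random dynamical system is a map $\Phi$ from $\R^+\times\Omega\times V$ to the nonempty closed subsets of $V$ such that
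\[
\Phi(0,\omega,x)=\{x\},\qquad\Phi(t+s,\omega,x)=\Phi(t,\theta_s\omega,\Phi(s,\omega,x)),
\]
and $\{(t,\omega,x):\Phi(t,\omega,x)\cap U\ne\emptyset\}$ is product measurable for every open $U$. We set
\[
\Phi(t,\omega,u_0)=\{u(t):u\in\mathcal F(u_0,\omega)\}.
\]

\begin{theorem}\label{mrds}
Let $G\in\cG^\eta$ with $\eta>1/H-1$. Then $\Phi$ is a strict multivalued random dynamical system. It has compact values and is upper semicontinuous in $(t,\omega,u_0)$.
\end{theorem}
\begin{proof}
The cocycle identity follows from Lemma \ref{cat}. Suppose $(t_n,\omega^n,u_0^n)\to(t,\omega,u_0)$ and $y_n\in\Phi(t_n,\omega^n,u^n_0)$. By Theorem \ref{ex}, $(y_n)$ has a cluster point in $\Phi(t,\omega,u_0)$. This gives compactness and upper semicontinuity, and shows that $\{\Phi\cap U\neq\emptyset\}$ is closed when $U$ is closed. An open set is a countable union of closed sets, and the three factors are separable. Measurability follows.
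\end{proof}

\section{Uniqueness of solutions in finite dimensions}\label{s5}

In this section $V=\R^d$, with norm $|\cdot|$, and we realize the noise as $\omega=Q^{1/2}B$ with $B$ a standard $d$-dimensional fBm. We first split $B$ into two parts. Against one of them bounded functions of the past can be integrated, and against the other bounded functions of the future. Put $c_H=(8\sin^2\pi H)^{-1}$.

\begin{lemma}\label{split}
On a suitable probability space $B=B^++B^-$, where $B^\pm$ are constant multiples of standard fBms with the following property. Let $h:[s,t]\to\R^d$ be a process with $\beta$-H\"older paths, and let $|h|\le m$ for a constant $m$. If each $h(r)$ is measurable with respect to the increments of $B$ on $(-\infty,r]$, then
\[
\E\exp\int_s^th\cdot dB^+\le\exp\big(c_Hm^2(t-s)^{2H}\big).
\]
If each $h(r)$ is measurable with respect to the increments of $B$ on $[r,\infty)$, then the same bound holds for $B^-$.
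\end{lemma}
\begin{proof}
Let $\kappa=H-1/2$, and for $s<t$ consider the Mandelbrot--Van Ness kernels \cite{MVN}
\[
k^+_{s,t}(r)=a\big((r-s)_+^\kappa-(r-t)_+^\kappa\big),\qquad k^-_{s,t}(r)=a\big((t-r)_+^\kappa-(s-r)_+^\kappa\big),
\]
with $a>0$ chosen so that $\|k^\pm_{s,t}\|_{L^2(\R)}=(t-s)^H$. They are nonnegative and additive in the interval $[s,t]$. Their supports are $[s,\infty)$ and $(-\infty,t]$ respectively. They are multiples of the two fractional integrals of order $\kappa$ of $1_{[s,t]}$, so their Fourier transforms are
\[
\widehat{k^\pm_{s,t}}(\zeta)=a\Gamma(\kappa+1)|\zeta|^{-\kappa}e^{\mp i\pi\kappa\operatorname{sgn}(\zeta)/2}\,\widehat{1_{[s,t]}}(\zeta).
\]
Let $U$ be the orthogonal operator on real $L^2(\R)$ with Fourier multiplier $e^{i\pi\kappa\operatorname{sgn}\zeta}$. Then $Uk^+_{s,t}=k^-_{s,t}$ and $U+U^{-1}=2\cos\pi\kappa=2\sin\pi H$. Therefore
\begin{equation}\label{ker}
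k^+_{s,t}+Uk^-_{s,t}=2\sin(\pi H)\,k^-_{s,t}.
\end{equation}
Let $W$ be a $d$-dimensional white noise on $\R$. Then $\widetilde W(f)=W(Uf)$ is another one. Define processes vanishing at $0$ by
\begin{gather*}
B(t)-B(s)=W(k^-_{s,t})=\widetilde W(k^+_{s,t}),\\
B^+(t)-B^+(s)=\frac{W(k^+_{s,t})}{2\sin\pi H},\qquad B^-(t)-B^-(s)=\frac{\widetilde W(k^-_{s,t})}{2\sin\pi H}.
\end{gather*}
Then $B$ and $2\sin(\pi H)B^\pm$ are standard fBms, and we take their H\"older versions. By \eqref{ker}, $B=B^++B^-$.

The increments of $B$ on $(-\infty,r]$ depend only on $W$ restricted to $(-\infty,r]$. Hence, in the first case and for a partition $(t_i)$ of $[s,t]$, the process $f=\sum_ih(t_i)k^+_{t_i,t_{i+1}}$ is adapted to the filtration of $W$, and
\[
\sum_ih(t_i)\cdot(B^+(t_{i+1})-B^+(t_i))=\frac1{2\sin\pi H}\int_s^\infty f\cdot dW
\]
is an It\^o integral. Since the kernels are nonnegative, $|f|\le mk^+_{s,t}$, so $\int|f|^2\le m^2(t-s)^{2H}$. The exponential supermartingale gives the asserted bound for the Riemann sums, and Fatou's lemma gives it for the Young integral.

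The increments of $B$ on $[r,\infty)$ depend only on $\widetilde W$ restricted to $[r,\infty)$. In the second case the same argument therefore applies to $\sum_ih(t_{i+1})k^-_{t_i,t_{i+1}}$ and $\widetilde W$, with time reversed.
\end{proof}

Let $\cO$ be an open ball. Let $b$ and $\sigma=(\sigma_1,\dots,\sigma_d)$ be smooth vector fields with compact support in $\cO$ and Lipschitz constants at most $L$. We use the following standard facts \cite[Chapters 10 and 11]{FV}. The Young equation $dX=b(X)dt+\sigma(X)dB$ generates a flow of diffeomorphisms $\phi_{s,t}$ of $\cO$, $s,t\in\R$, with $\phi_{t,s}=\phi_{s,t}^{-1}$. The map $\phi_{s,t}$ is a continuous function of the increments of $B$ between $s$ and $t$, in the H\"older topology. The derivative $Z(t)=D\phi_{0,t}(x)$ solves
\begin{equation}\label{lin}
dZ=dM\,Z,\qquad M(t)=\int_0^tDb(\phi_{0,r}(x))\,dr+\sum_j\int_0^tD\sigma_j(\phi_{0,r}(x))\,dB^j(r).
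\end{equation}
By the chain rule, $dZ^{-1}=-Z^{-1}dM$ and $\det Z=\exp\operatorname{tr}M$.

We write $\langle\cdot\rangle$ for the expectation when, in addition, $x$ is uniformly distributed in $\cO$ and independent of the noise. The point of the next two lemmas is that their constants involve no second derivatives of $b$ or $\sigma$.

\begin{lemma}\label{gauss}
There is $C=C(T,L,d,H)$ such that for every smooth bounded $h:\R^d\to\R^d$ and $0\le s<t\le T$,
\[
\Big\langle\exp\int_s^th(\phi_{0,r}(x))\cdot dB(r)\Big\rangle\le C\exp\big(6c_H\|h\|_\infty^2(t-s)^{2H}\big).
\]
\end{lemma}
\begin{proof}
Put $I^\pm=\int_s^th(\phi_{0,r}(x))\cdot dB^\pm(r)$, $v=c_H\|h\|_\infty^2(t-s)^{2H}$ and $\rho=\det D\phi_{0,T}(x)$. For $\lambda\in\R$ we claim that
\begin{equation}\label{fb}
\langle e^{\lambda I^+}\rangle\le e^{\lambda^2v},\qquad\langle\rho\,e^{\lambda I^-}\rangle\le e^{\lambda^2v}.
\end{equation}
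The first bound is Lemma \ref{split} for each fixed $x$. For the second, fix the noise and substitute $y=\phi_{0,T}(x)$. Then $\rho\,dx=dy$ and $\phi_{0,r}(x)=\phi_{T,r}(y)$. For fixed $y$ the latter depends only on the increments of $B$ on $[r,T]$, so Lemma \ref{split} applies again.

By \eqref{lin}, $|\log\rho-N^+-N^-|\le C$, where $N^\pm$ are the integrals $I^\pm$ for $h=(\operatorname{div}\sigma_j)_j$ and $[s,t]=[0,T]$. Writing $\rho^{-1}=\rho^{1/2}\rho^{-3/2}$ and using \eqref{fb} for $N^\pm$, we get
\[
\langle\rho^{-1}\rangle\le C\big\langle\rho^{1/2}e^{-3N^-/2}e^{-3N^+/2}\big\rangle\le C\langle\rho\,e^{-3N^-}\rangle^{1/2}\langle e^{-3N^+}\rangle^{1/2}\le C .
\]
H\"older's inequality and \eqref{fb} now give
\[
\langle e^{I^++I^-}\rangle\le\langle e^{2I^+}\rangle^{1/2}\langle\rho\,e^{4I^-}\rangle^{1/4}\langle\rho^{-1}\rangle^{1/4}\le Ce^{6v}.\qedhere
\]
\end{proof}

\begin{lemma}\label{flow}
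For $\vartheta\in(0,1)$ and a compact interval $J$, let $K$ be the least constant such that
\[
|\phi_{s,t}(x)-\phi_{s,t}(y)|\le K|x-y|^\vartheta\quad\text{for all }s,t\in J,\ x,y\in\cO .
\]
Then $\E K\le C(\vartheta,|J|,L,\cO,H)$.
\end{lemma}
\begin{proof}
By stationarity of the increments, take $J=[0,T]$. Apply Lemma \ref{gauss} to real multiples of the entries of $D\sigma$. This gives $\langle|M(t)-M(s)|^p\rangle^{1/p}\le C\sqrt p\,(t-s)^H$ for $p\ge1$. By dyadic chaining, for $p\ge2/(H-\beta)$,
\[
\langle[M]_\beta^p\rangle^{1/p}\le C\sqrt p\sum_{k\ge0}2^{k(\beta+1/p-H)}\le C\sqrt p .
\]
Thus $\langle\exp(\eps[M]^2_\beta)\rangle\le C$ for some $\eps>0$ depending only on the same data.

On $I=[a,a+\tau]$, \eqref{dy} and \eqref{lin} give $[Z]_{\beta,I}\le c[M]_\beta(|Z(a)|+\tau^\beta[Z]_{\beta,I})$. If $c[M]_\beta\tau^\beta\le1/2$, it follows that $\sup_I|Z|\le2|Z(a)|$. The same holds for $Z^{-1}$. Hence
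\[
Z^*:=\sup_{t\le T}\big(|Z(t)|+|Z(t)^{-1}|\big)\le C\exp\big(C[M]_\beta^{1/\beta}\big).
\]
Since $1/\beta<2$, each moment $\langle(Z^*)^p\rangle$ is bounded in terms of $p$ and the data. For $t\le T$, using a change of variables in the second integral,
\[
\int_\cO|D\phi_{0,t}|^p\,dx\le\int_\cO(Z^*)^p\,dx,\qquad\int_\cO|D\phi_{t,0}|^p\,dy\le\int_\cO(Z^*)^{p+d}\,dx .
\]
Choose $p$ with $1-d/p=\sqrt\vartheta$. By Morrey's inequality, all the maps $\phi_{0,t}$ and $\phi_{t,0}$, $t\le T$, are $\sqrt\vartheta$-H\"older with one random constant whose moments are bounded in terms of the data. Finally, $\phi_{s,t}=\phi_{0,t}\circ\phi_{s,0}$.
\end{proof}

We come to the main result of the section.

\begin{theorem}\label{fin}
Let $\dim V<\infty$ and let $F$ and $G$ be Lipschitz. There is a $\theta$-invariant Borel set $\Omega_0$ with $\PP(\Omega_0)=1$ such that \eqref{P} has exactly one solution for every $\omega\in\Omega_0$ and every $u_0\in V$. On $\Omega_0$, $\Phi$ is a single-valued random dynamical system, jointly continuous in $(t,\omega,u_0)$. Each $\Phi(t,\omega,\cdot)$ is a homeomorphism of $V$, and it and its inverse are locally H\"older of every order less than $1$.
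\end{theorem}
\begin{proof}
For $R\in\mathbb N$, multiply $A+F$ and $G$ by a smooth cutoff that equals $1$ on $\{|x|\le R\}$ and is supported in $\{|x|<R+1\}$. Then mollify at scale $1/n$. The resulting $b^n,G^n$ have compact support in $\cO=\{|x|<R+2\}$ and are bounded and Lipschitz uniformly in $n$. On $\{|x|\le R\}$ they are within $C/n$ of $A+F$ and $G$. Let $\phi^n$ be their flow, driven by $\omega$, and let $K_n$ be its constant from Lemma \ref{flow}.

Let $\Omega_0$ be the set of $\omega$ such that $\liminf_nK_n<\infty$ for all $R\in\mathbb N$, all $J=[-k,k]$ with $k\in\mathbb N$, and all rational $\vartheta\in(0,1)$. Each $K_n$ is lower semicontinuous in $\omega$, so $\Omega_0$ is Borel. It has full measure by Lemma \ref{flow} and Fatou's lemma. It is invariant because $\phi^n_{s,t}(\theta_\tau\omega)=\phi^n_{s+\tau,t+\tau}(\omega)$.

Fix $\omega\in\Omega_0$, $R$, $t>0$ and a rational $\vartheta\in(1/(2\beta),1)$. Choose $J\supset[0,t]$ and a subsequence along which $K_n\le K<\infty$. Let $u$ be any solution with $|u|\le R$ on $[0,t]$. As $A$ is bounded, Theorem \ref{ex} shows that $u$ and the trajectories of $\phi^n$ in $\cO$ are $\beta$-H\"older on $[0,t]$, uniformly in $n$. Put $t_i=it/N$. Comparing both equations with one Euler step by means of \eqref{dy}, we find
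\[
|u(t_{i+1})-\phi^n_{t_i,t_{i+1}}(u(t_i))|\le C(N^{-2\beta}+n^{-1}).
\]
Therefore
\begin{align*}
|u(t)-\phi^n_{0,t}(u(0))|&\le\sum_{i<N}\big|\phi^n_{t_{i+1},t}(u(t_{i+1}))-\phi^n_{t_{i+1},t}\big(\phi^n_{t_i,t_{i+1}}(u(t_i))\big)\big|\\
&\le CKN(N^{-2\beta}+n^{-1})^\vartheta .
\end{align*}
Let $n\to\infty$ and then $N\to\infty$. Since $2\beta\vartheta>1$, we get $u(t)=\lim_n\phi^n_{0,t}(u(0))$ along a subsequence that does not depend on $u$. If $v$ is another solution with $|v|\le R$, the H\"older bounds for $\phi^n_{0,t}$ and $\phi^n_{t,0}$ pass to the limit:
\begin{equation}\label{bih}
|u(t)-v(t)|\le K|u(0)-v(0)|^\vartheta,\qquad|u(0)-v(0)|\le K|u(t)-v(t)|^\vartheta .
\end{equation}
As $R$ is arbitrary, this proves uniqueness and injectivity.

The time-reversed equation is again of the form \eqref{P}, with $-2A-F$ in place of $F$. Theorem \ref{ex} therefore gives surjectivity, and shows that one $R$ serves for all solutions whose initial or final values lie in a given bounded set. The local H\"older bounds follow from \eqref{bih}. Joint continuity and the cocycle property follow from Theorem \ref{mrds}.
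\end{proof}

\begin{remark}
Peano's example shows that the exponent $1$ cannot be lowered. Let $1/\beta-1<\eta<1$, $F=-A$ and $G(u)v=(v,v_*)|(u,e_1)|^\eta e_1$. By the chain rule, both $0$ and $((1-\eta)\xi_+)^{1/(1-\eta)}e_1$ are solutions with $u_0=0$, and they differ almost surely.
\end{remark}

\section{Uniqueness of solutions in Hilbert spaces}\label{s6}

Now $V$ is arbitrary and $\gamma=1/H-1$. Since $1-\gamma<H$ and the solutions do not depend on $\beta$, we may assume in this section that $\beta>1-\gamma$. This only replaces $\Omega$ by an invariant Borel subset of full measure. Define
\[
\Lambda(t,h)=h^H+h\int_h^\infty r^{\beta-2}[\omega]_{\beta,[t-r,t+r]}\,dr,\qquad\Theta_N(t)=\sum_{n=0}^N2^n\Lambda(t,2^{-n})^{1/H}.
\]
By scaling and Fernique's theorem, the $L^p(\PP)$-norm of $[\omega]_{\beta,[t-r,t+r]}$ is $c_pr^{H-\beta}$. Hence that of $\Lambda(t,h)$ is at most $c_ph^H$, and that of $\Theta_N(t)$ is at most $c_p(N+1)$. Put $q=1/(1-\beta)$. By Fatou's lemma, the Borel set
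\[
\Omega_1=\Big\{\omega:\liminf_{N\to\infty}N^{-1}\|\Theta_N\|_{L^q(-k,k)}<\infty\text{ for all }k\in\mathbb N\Big\}
\]
has full measure. It is invariant, because shifting $\omega$ translates $\Theta_N$.

\begin{lemma}\label{osc}
Let $u$ be a solution on $[0,1/2]$ and $w=u-S(\cdot)u_0$. There is $C$ such that $\osc_Iw+\osc_I\omega\le C\Lambda(t,h)$ for all intervals $I\subset[0,1/2]$, all $t\in I$ and all $h\ge2|I|$.
\end{lemma}
\begin{proof}
For $\tau\in I$, $r>0$ and $\rho=\max(h,2r)$, Lemma \ref{young} gives
\[
\|Y_u(\tau)-Y_u(\tau-r)\|\le C\big(r^H+r^\beta[\omega]_{\beta,[t-\rho,t+\rho]}\big).
\]
Insert this in \eqref{mr}, split the integral at $r=h/2$, and use $h^\beta[\omega]_{\beta,[t-h,t+h]}\le\Lambda(t,h)$. The last inequality also bounds $\osc_I\omega$.
\end{proof}

\begin{theorem}\label{crit}
Let $F$ be Lipschitz and $G\in\cG^{1/H}$. Then \eqref{P} has exactly one solution for every $\omega\in\Omega_1$ and $u_0\in V$. Hence $\Phi$ is a single-valued continuous random dynamical system on $\Omega_1$.
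\end{theorem}
\begin{proof}
Let $u,v\in\mathcal F(u_0,\omega)$. By Lemma \ref{cat} and the invariance of $\Omega_1$, it suffices to show that $u=v$ on some interval $[0,T_0]$ with $0<T_0\le1/2$. Constants may depend on $u,v,\omega$, but not on $N$ or on subintervals of $[0,1/2]$. Put
\[
z=u-v,\quad Y=Y_u-Y_v,\quad g=G(u)-G(v),\quad w=(\cC Y_u,\cC Y_v),
\]
and let $\alpha=\min(\beta,\gamma)$ and $\nu=\alpha+\beta-1>0$. From $g=\int_0^1DG(v+\vartheta z)z\,d\vartheta$ and \eqref{sg} we get, for $s<t$,
\begin{equation}\label{g}
\|g(t)-g(s)\|\le C\|z(t)-z(s)\|+C\|z(s)\|\Big(\Big(\frac{t-s}t\Big)^\alpha+\|w(t)-w(s)\|^\gamma\Big).
\end{equation}
We also have $[g]_\alpha<\infty$. Indeed, replacing $w(t)$ by $w(s)$ in $g(t)$ costs $C(t-s)^\beta$, since $G$ is Lipschitz. Then replacing $S(t)u_0$ by $S(s)u_0$ costs $C\|z(s)\|((t-s)/t)^\alpha$, and $\|z(s)\|\le Cs^\beta\le Ct^\alpha$.

Let $J=[a,b]\subset[0,1/2]$, $m=\|z\|_{\beta,\beta,J}$ and $a<s<t\le b$. We estimate the double sum in \eqref{dy}. To the level $k$ associate the integer $n\ge0$ with $2^{-n-2}<2^{-k}(t-s)\le2^{-n-1}$. Distinct levels have distinct $n$. Since $[g]_\alpha<\infty$, the levels with $n>N$ contribute at most $C2^{-\nu N}(t-s)$.

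For the other levels use \eqref{g}. Its terms without $w$ contribute at most $Cm(t-s)^\beta$, as in Lemma \ref{young}. By Lemma \ref{osc} and $1+\gamma=1/H$, the remaining term contributes on each $I\in\mathcal D_k$ at most
\[
Cm(\osc_Iw)^\gamma\osc_I\omega\le Cm\int_I2^n\Lambda(r,2^{-n})^{1/H}\,dr .
\]
Summing, and adding the drift and the term $g(s)(\omega(t)-\omega(s))$, we obtain
\[
\|Y(t)-Y(s)\|\le Cm\Big((t-s)^\beta+\int_s^t\Theta_N\,dr\Big)+C2^{-\nu N}(t-s).
\]
Now $\int_s^t\Theta_N\le(t-s)^\beta\|\Theta_N\|_{L^q(J)}$, and $m\le2\|z(a)\|+c|J|^\beta[Y]_{\beta,J}$ by Lemmas \ref{cat} and \ref{conv}. Hence there is $C_1$ such that
\begin{equation}\label{step}
C_1|J|^\beta\big(1+\|\Theta_N\|_{L^q(J)}\big)\le\tfrac12\quad\Longrightarrow\quad\sup_J\|z\|\le4\|z(a)\|+C_12^{-\nu N}.
\end{equation}

There is $K$ such that $\|\Theta_N\|_{L^q(0,1)}\le KN$ for infinitely many $N$. For such $N$ let $\ell=\lceil\nu N/8\rceil$. Cut $[0,T_0]$ into at most $2\ell$ intervals $J$ with $|J|\le T_0/\ell$ and $\int_J\Theta_N^q\le(KN)^q/\ell$. On each of them
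\[
|J|^\beta\big(1+\|\Theta_N\|_{L^q(J)}\big)\le T_0^\beta(1+KN/\ell)\le T_0^\beta(1+8K/\nu).
\]
So \eqref{step} applies to all of them if $T_0$ is small, independently of $N$. As $z(0)=0$, iteration gives
\[
\sup_{[0,T_0]}\|z\|\le C_14^{2\ell}2^{-\nu N}\le16C_12^{-\nu N/2}.
\]
Let $N\to\infty$.
\end{proof}

\section{Optimality of the exponents in infinite dimensions}\label{s7}

Let $\dim V=\infty$, $F=0$ and again $\gamma=1/H-1$. We shall choose indices $1<i_1<i_2<\cdots$ such that $\mu_n=\lambda_{i_n}$ satisfies $\mu_1\ge2$ and $\mu_{n+1}\ge2\mu_n$. Put
\[
\eps_n=n^{-1}\mu_n^{-H},\qquad\bar e=\sum_nn^{-1}e_{i_n},\qquad y=(u,e_1),\qquad x_n=(u,e_{i_n})/\eps_n .
\]
Both counterexamples have the form
\begin{equation}\label{Gf}
G(u)v=(v,v_*)(\bar e+f(u)e_1)
\end{equation}
with $f:V\to\R$ bounded. These operators have rank one, so their regularity is the same in the Hilbert--Schmidt norm used in \cite{GSV}. The equations \eqref{coord} for $x_n$ and $y$ read
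\begin{equation}\label{sys}
dx_n=-\mu_nx_n\,dt+\mu_n^H\,d\xi,\qquad dy=-\lambda_1y\,dt+f(u)\,d\xi .
\end{equation}
In particular $x_n(t)$ is determined by $\xi$ and $(u_0,e_{i_n})$. Let
\[
\chi(x)=-e^{-x^2/2},\qquad\Psi(x)=x\chi'(x)=x^2e^{-x^2/2}\ge0 .
\]

\begin{lemma}\label{erg}
There is a constant $m>0$ such that almost surely, for all $u_0\in V$,
\[
\sup_{t\le1}\Big|\int_0^t\Psi(x_n(r))\,dr-mt\Big|=O(n^{-3}).
\]
\end{lemma}
\begin{proof}
The stationary solution $\bar x_n$ of the first equation in \eqref{sys} has the law of $X(\mu_n\cdot)$, where $X$ is the stationary fractional Ornstein--Uhlenbeck process. This process is Gaussian, and its covariance at lag $t$ is $O(|t|^{2H-2})$ by \cite[Theorem 2.3]{CKM}. Expanding $\Psi$ in Hermite polynomials gives the same bound for the covariance of $\Psi(X)$. Put $m=\E\Psi(X(0))$. For $t\le1$, the integral $\int_0^t\Psi(\bar x_n)\,dr$ then has mean $mt$ and variance at most $C\mu_n^{2H-2}$.

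By Chebyshev's inequality, the probability of a deviation larger than $n^{-3}$ at one of the times $j/n^3\le1$ is at most $Cn^9\mu_n^{2H-2}$. This is summable, as $\mu_n\ge2^n$. Since $\Psi$ is bounded, the Borel--Cantelli lemma proves the claim for $\bar x_n$. It also gives $|\bar x_n(0)|\le n$ for large $n$, and then
\[
\int_0^1|x_n-\bar x_n|\,dr\le\mu_n^{-1}\big(n\mu_n^H\|u_0\|+n\big)=O(n^{-3}).
\]
As $\Psi$ is Lipschitz, the claim follows.
\end{proof}

\begin{theorem}\label{nonex}
If $\dim V=\infty$, there is a bounded $G\in\cG^{1/H-1}$ such that, almost surely, \eqref{P} with $F=0$ has no solution for any $u_0\in V$ on any interval $[0,T]$. More precisely, if $u$ is continuous, $u(0)=u_0$, and the $x_n$ satisfy \eqref{sys}, then on every $[s,t]\subset[0,\min(T,1)]$ with $s<t$ the Riemann sums of $\int_s^t(G(u)\,d\omega,e_1)$ tend to $+\infty$ along a sequence of uniform partitions, for any choice of evaluation points.
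\end{theorem}
\begin{proof}
Choose the indices so that also $\mu_{n+1}^{1-H}\ge e^{\mu_n}$, and let $f(u)=\sum_n\eps_n^\gamma\chi'(x_n)$. Since $\eps_{n+1}\le2^{-H}\eps_n$ and $0<\gamma<1$,
\[
|f(u)-f(v)|\le C\sum_n\eps_n^\gamma\min(1,\|u-v\|/\eps_n)\le C\|u-v\|^\gamma .
\]
We have $\eps_n^\gamma\mu_n^{1-H}=n^{-\gamma}$. The chain rule for $\chi(x_n)$ and Lemma \ref{erg} therefore give
\begin{equation}\label{drift}
\eps_n^\gamma\int_s^t\chi'(x_n)\,d\xi=n^{-\gamma}\int_s^t\Psi(x_n)\,dr+O(\mu_n^{-1})=m(t-s)n^{-\gamma}+O(n^{-3}).
\end{equation}
Consider a Riemann sum of $\int_s^tf(u)\,d\xi$ over $M_N=\lceil e^{\mu_N}\rceil$ equal intervals. By Lemma \ref{conv},
\[
[x_n]_{\beta,[0,1]}\le\mu_n|x_n(0)|+c\mu_n^H[\xi]_{\beta,[0,1]}\le C\mu_n^2 .
\]
By \eqref{dy}, the terms of $f$ with $n\le N$ thus contribute the sum of the integrals \eqref{drift}, up to an error $C\mu_N^2M_N^{1-2\beta}=O(1)$. The terms with $n>N$ contribute at most $CM_N\sum_{n>N}\eps_n^\gamma\le CM_N\mu_{N+1}^{H-1}=O(1)$ in absolute value. The Riemann sum is therefore $m(t-s)\sum_{n\le N}n^{-\gamma}+O(1)$, which tends to $+\infty$.
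\end{proof}

For the last theorem we assume that
\begin{equation}\label{gap}
\log\lambda_{i+1}=O(\lambda_i^\delta)\quad\text{as }i\to\infty,\text{ for every }\delta>0 .
\end{equation}
This holds, for instance, whenever $\lambda_i$ lies between two positive powers of $i$ for large $i$.

\begin{theorem}\label{nonun}
Let $\dim V=\infty$, $F=0$, and assume \eqref{gap}. There is a bounded $G\in\bigcap_{\eta<1/H}\cG^\eta$, in particular Lipschitz, such that almost surely $\Phi(t,\omega,u_0)$ contains more than one point for all $t>0$ and all $u_0\perp e_1$.
\end{theorem}
\begin{proof}
\emph{The coefficient.} Let $\mu_{n+1}$ be the least eigenvalue that is at least $2\mu_n$. By \eqref{gap}, the numbers $r_n=n^3\log(1/\eps_{n+1})$ are $O(\mu_n^\delta)$ for every $\delta>0$. Define
\[
P(u)=c_0\sum_n\frac{r_n\eps_n}{\mu_n}\chi(x_n)\tanh(y/\eps_n),\qquad f(u)=\frac{DP(u)\bar e}{1-DP(u)e_1},
\]
where $c_0\sum_nr_n/\mu_n=1/2$, so that $|DP(u)e_1|\le1/2$. The $j$-th derivative of the $n$-th term of $P$ is bounded by $C_jr_n\mu_n^{-1}\eps_n^{1-j}$. For $1<\eta<1/H$, the norm of this term in $C_b^{1+\eta}(V)$ is thus at most
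\[
Cr_n\mu_n^{-1}\eps_n^{-\eta}=Cr_nn^\eta\mu_n^{H\eta-1},
\]
which is summable. Hence $f\in C^\eta_b(V)$, and \eqref{Gf} has the stated regularity.

On the hyperplane $\{y=0\}$ we have $P=0$, and so $f=0$ because $\bar e\perp e_1$. For $u_0\perp e_1$, the function $u^0=S(\cdot)u_0+\cC(\xi\bar e)$ is therefore a solution with $y\equiv0$.

\emph{Removing the noise.} Let $u$ be any solution and $z=y-P(u)$. The function $f$ was chosen so that the coefficient $(1-DPe_1)f-DP\bar e$ of $d\xi$ in $dz$ vanishes. By \eqref{sys},
\begin{equation}\label{ode}
\dot z=-\lambda_1y\,(1-DP(u)e_1)+c_0\sum_nr_n\eps_n\Psi(x_n)\tanh(y/\eps_n).
\end{equation}
To justify this, apply the chain rule to the partial sums of $P$, which depend on finitely many coordinates. They converge in $C^2_b(V)$, so the integrals against $\xi$ tend to zero by Lemma \ref{young}. The series in \eqref{ode} converges uniformly.

\emph{Escape from the hyperplane.} Fix $\omega$ as in Lemma \ref{erg} and $u_0\perp e_1$. For $\delta>0$ take $u^\delta\in\mathcal F(u_0+\delta e_1,\omega)$. Its coordinates $x_n$ do not depend on $\delta$. Since $|P|\le|y|/2$, we have $z(0)>0$, and $\frac23z\le y\le2z$ whenever $z>0$. In that case $\eps_n\tanh(y/\eps_n)\ge\frac12\min(z,\eps_n)$, and the first term of \eqref{ode} is at least $-3\lambda_1z$. Hence $\zeta(t)=e^{3\lambda_1t}z(t)$ is positive and nondecreasing, and
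\begin{equation}\label{grow}
\dot\zeta\ge\tfrac12c_0r_n\Psi(x_n)\min(\zeta,\eps_n)\quad\text{for every }n .
\end{equation}
By Lemma \ref{erg} there is $n_0$, independent of $\delta$, such that for $n\ge n_0$
\[
\tfrac12c_0r_n\int_{1/(n+1)}^{1/n}\Psi(x_n)\,dr\ge\frac{c_0m\,r_n}{4n^2}\ge\log(1/\eps_{n+1}).
\]
For such $n$, the inequality $\zeta(1/(n+1))\ge\eps_{n+1}$ implies $\zeta(1/n)\ge\eps_n$. Otherwise $\zeta<\eps_n$ on $[1/(n+1),1/n]$, and integrating \eqref{grow} gives $\zeta(1/n)\ge1>\eps_n$, a contradiction. For all large $n$ we have $\zeta(1/n)\ge\zeta(0)\ge\eps_n$. By downward induction $\zeta(1/n)\ge\eps_n$ for every $n\ge n_0$. Thus
\[
(u^\delta(t),e_1)\ge\tfrac23e^{-3\lambda_1t}\eps_n\qquad\text{for }n\ge n_0,\ t\ge1/n,\ \delta>0 .
\]
By Theorem \ref{ex}, along a sequence $\delta\to0$ the $u^\delta$ converge to some $u\in\mathcal F(u_0,\omega)$. It satisfies $(u(t),e_1)>0=(u^0(t),e_1)$ for all $t>0$.
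\end{proof}

\begin{remark}
Both solutions are adapted, so pathwise uniqueness fails in the probabilistic sense as well. Indeed $u^\delta=u^0+ye_1$, and the right-hand side of \eqref{ode} is a function of $(u^0(t),z)$ that is locally Lipschitz in $z>0$. Hence $u^\delta$ is unique and adapted, and its first coordinate is monotone in $\delta$. The limit as $\delta\downarrow0$ therefore exists without passing to a subsequence.
\end{remark}

We close with a parabolic equation.

\begin{example}
Let $D\subset\R^d$ be a bounded smooth domain, $V=L^2(D)$, and $A$ the Dirichlet Laplacian. Let $F$ be the Nemytskii operator of a continuous function of linear growth. Given an $\eta$-H\"older function $g:\R\to\R$, $\eta\le1$, and a bounded operator $K:V\to L^\infty(D)$, put $G(u)v=g(u)\,Kv$. By H\"older's inequality,
\[
\|G(u_1)-G(u_2)\|_{L(V)}\le\|K\|\,[g]_\eta\,|D|^{(1-\eta)/2}\|u_1-u_2\|^\eta .
\]
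So Theorem \ref{mrds} applies when $\eta>1/H-1$, for instance to $g(z)=\sqrt{|z|}$ when $H>2/3$. By Weyl's law, $A$ satisfies \eqref{gap}. For this operator, almost sure existence for all $G\in\cG^\eta$ therefore holds if and only if $\eta>1/H-1$. In that range, $\Phi$ is almost surely single-valued for all Lipschitz $F$ and all $G\in\cG^\eta$ if and only if $\eta\ge1/H$.
\end{example}

\end{document}
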